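\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\coker}{coker}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
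\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title{\textbf{\textsc{Principal series quotients and the locally analytic cosocle of completed cohomology}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi(\rho)$ be a Hecke eigenspace in the completed cohomology of a definite unitary group of any rank which is split above $p$. The locally analytic socle conjecture concerns the subrepresentations of $\Pi(\rho)^{\an}$. We study its quotients. We work under a smoothness hypothesis on $\rho$, which holds for every automorphic $\rho$ that is irreducible over the cyclotomic tower. We prove that a locally analytic principal series is a quotient of $\Pi(\rho)^{\an}$ if and only if an explicit twist of its character defines a point of the eigenvariety above $\rho$, and we compute the multiplicity. This determines all irreducible quotients of Orlik--Strauch type. For automorphic $\rho$ they are indexed by the refinements and do not depend on the Hodge filtration; in the Steinberg case there is exactly one. There is no condition on slopes, monodromy or criticality, nor on the ramification of the $p$-adic fields.
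\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$ and an integer $n\geq 2$. To an $n$-dimensional Galois representation $\rho$, completed cohomology attaches a locally analytic representation $\Pi(\rho)^{\an}$, and the locally analytic part of the $p$-adic Langlands program asks for its structure. In this paper we determine its principal series quotients.

Most of what is known for general $n$ concerns subrepresentations. Breuil's socle conjecture \cite{Br} predicts which Orlik--Strauch representations embed into $\Pi(\rho)^{\an}$. It was proved by Breuil--Hellmann--Schraen \cite{BHS3} in the generic crystalline case under the Taylor--Wiles hypotheses. Breuil--Ding \cite{BD} treated generic potentially crystalline representations, and He \cite{He} treated the Steinberg case under a hypothesis on the trianguline variety. These works use Emerton's Jacquet functor and its adjunction formulas, which produce maps \emph{into} $\Pi(\rho)^{\an}$.

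For $\GL_2(\Q_p)$ the other end of the representation is also known. If $\rho$ is trianguline, then $\Pi(\rho)^{\an}$ is in general an extension of two principal series. This was conjectured by Emerton and proved by Colmez \cite{Co} and Liu--Xie--Zhang \cite{LXZ}; see also \cite{Do} and \cite{SW}. The proofs use the construction of $\Pi(\rho)$ from $(\varphi,\Gamma)$-modules, which is not available for other groups. Principal series quotients are known modulo $p$ for unramified $\GL_2$ under genericity assumptions (\cite{HW}, \cite{BHHMS}), and they are suggested in the ordinary case by Breuil--Herzig \cite{BH}. We obtain them for $\GL_n$ over any $p$-adic field and in any slope.

We first describe the global setup, which is that of \cite[Section 5.1]{BHS3}. Let $F^+\neq\Q$ be totally real and let $F/F^+$ be a CM extension in which every place of the set $S_p$ of places above $p$ splits. Let $\mathbf G$ be a unitary group in $n$ variables for $F/F^+$ which is compact at infinity and becomes $\GL_n$ over $F$. Put $L_v=F^+_v$ and
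\[
G=\mathbf G(F^+\otimes\Q_p)\cong\prod_{v\in S_p}\GL_n(L_v).
\]
Let $B=TN$ be the upper triangular Borel subgroup of $G$. The dimensions of $N$ and $B$ over $\Q_p$ are
\[
d=[F^+:\Q]\,\frac{n(n-1)}2,\qquad b=[F^+:\Q]\,\frac{n(n+1)}2 .
\]
Fix a tame level $U^p$, hyperspecial outside a finite set $S\supseteq S_p$, and a large finite extension $E/\Q_p$. Let $\widehat S$ be the space of continuous $E$-valued functions on $\mathbf G(F^+)\backslash\mathbf G(\mathbf A_{F^+}^\infty)/U^p$, localized at an absolutely irreducible residual representation $\overline\rho$. Let $\TT$ be the completed spherical Hecke algebra acting faithfully on $\widehat S$. An $E$-point of $\Spec\TT[1/p]$ gives a representation $\rho:\Gal_F\to\GL_n(E)$. We write $\fm_\rho$ for its maximal ideal and put
\[
\Pi(\rho):=\widehat S[\fm_\rho].
\]

For a continuous character $\delta$ of $T$, let $S^\dagger_\delta$ be the space of overconvergent forms with the weight of $\delta$. It carries the Hecke operators $U_t$ at $p$ (see Section \ref{notation}). Let $\fm_{\rho,\delta}$ be the ideal generated by $\fm_\rho$ and the $U_t-\delta(t)$. The generalized eigenspace
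\[
S^\dagger(\rho,\delta):=S^\dagger_\delta[\fm_{\rho,\delta}^\infty]
\]
is finite dimensional, and it is nonzero exactly when $(\rho,\delta)$ lies on the eigenvariety $Y=Y(U^p,\overline\rho)$. Finally, let $I(\eta)=(\Ind_B^G\eta)^{\an}$ be the unnormalized locally $\Q_p$-analytic principal series, and put
\[
\chi(t):={\det}_{\Q_p}(\mathrm{Ad}\,t\mid\Lie N)=\prod_{v\in S_p}\prod_{i<j}\mathrm N_{L_v/\Q_p}(t_{v,i}/t_{v,j}).
\]

\begin{hypothesis}\label{hyp}
At least one of the following holds.
\begin{itemize}
\item[(a)] The tangent space of $\Spec\TT[1/p]$ at $\rho$ has dimension at most $b$.
\item[(b)] The Taylor--Wiles hypotheses of \cite[Section 5.1]{BHS3} hold, $U^p$ is sufficiently small, and every $v\in S$ splits in $F$ and satisfies $\Hom_{\Gal_{F^+_v}}(\rho,\rho(1))=0$.
\end{itemize}
\end{hypothesis}

Condition (a) is Zariski open. By a theorem of Thorne, it holds for every automorphic $\rho$ which is irreducible over $F(\zeta_{p^\infty})$ (Lemma \ref{automorphic}). Our main result is the following.

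\begin{thm}[Theorem \ref{main}]\label{intromain}
Assume Hypothesis \ref{hyp}. For every continuous character $\delta$ of $T$ there is an isomorphism
\[
\Hom_G\big(\Pi(\rho)^{\an},I(\delta\chi)\big)\cong\big(S^\dagger(\rho,\delta)/\fm_{\rho,\delta}S^\dagger(\rho,\delta)\big)^*,
\]
and every nonzero map on the left is surjective. Thus $I(\delta\chi)$ is a quotient of $\Pi(\rho)^{\an}$ if and only if $(\rho,\delta)\in Y$.
\end{thm}

So the Hecke \emph{coinvariants} of overconvergent forms describe quotients of $\Pi(\rho)^{\an}$, just as Hecke eigenforms describe subrepresentations. On the side of subrepresentations, the point $(\rho,\delta)$ is related to the induction of $\delta\delta_B^{-1}$ from the opposite Borel subgroup, where $\delta_B=|\chi|_p$. For $\GL_2(\Q_p)$, this induction and $I(\delta\chi)$ are the two principal series in Emerton's conjecture.

We say that an irreducible admissible representation is \emph{of Orlik--Strauch type} if it embeds into $(\Ind_P^GW\otimes\pi)^{\an}$ for a parabolic subgroup $P\supseteq B$, where $W$ is a finite dimensional locally analytic representation and $\pi$ is a smooth admissible representation of finite length of the Levi factor. This class contains the irreducible representations $\mathcal F_P^G(\cdot,\cdot)$ of \cite{OS2}, and hence all those in the socle conjecture. We call $\delta$ \emph{dominant} if
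\[
\wt_\tau(\delta_{v,i})-\wt_\tau(\delta_{v,j})+j-i\notin\Z_{<0}\qquad\text{for all $v\in S_p$, $\tau:L_v\hookrightarrow E$ and $i<j$.}
\]

\begin{thm}[Locally analytic cosocle, Theorem \ref{cosocle}]\label{introcosocle}
Assume Hypothesis \ref{hyp}. The irreducible quotients of $\Pi(\rho)^{\an}$ of Orlik--Strauch type are exactly the $I(\delta\chi)$ with $\delta$ dominant and $(\rho,\delta)\in Y$.
\end{thm}

For automorphic $\rho$ this list is explicit and local. In this case $\Pi(\rho)$ contains $V_\lambda\otimes\pi_p$, where $V_\lambda$ is algebraic with highest weight character $z^\lambda$, and $\pi_p$ is the component at $p$ of an automorphic representation.

\begin{cor}[Corollary \ref{classical}]\label{introclassical}
Let $\rho$ be automorphic and irreducible over $F(\zeta_{p^\infty})$. The irreducible quotients of $\Pi(\rho)^{\an}$ of Orlik--Strauch type are the $I(z^\lambda\psi\chi)$, where $\psi$ runs over the characters of $T$ occurring in the unnormalized Jacquet module $(\pi_p)_N$. In particular:
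\begin{itemize}
\item[(1)] such a quotient exists if and only if $\rho$ is trianguline at all places above $p$;
\item[(2)] if $\pi_p$ is the Steinberg representation twisted by a character $\beta$ of $G$, the only such quotient is $I(z^\lambda\beta\delta_B\chi)$, whether or not $\rho$ is critical.
\end{itemize}
\end{cor}

Unlike the list for the socle, this list does not see the Hodge filtration. The filtration is seen by the \emph{reducible} principal series quotients. Indeed, by Theorem \ref{intromain}, $I(z^{ww_0\cdot\lambda}\psi\chi)$ is a quotient exactly when the corresponding companion point exists. In the situation of \cite[Theorem 5.3.3]{BHS3}, this means that $w\geq w_\psi$, where $w_\psi$ is the relative position of the refinement $\psi$ and the Hodge filtration.

We also prove two complements. The first does not need Hypothesis \ref{hyp}, and the second concerns the Banach representation itself.

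\begin{thm}[Theorems \ref{main} and \ref{ordinary}]\label{introcomplement}
Let $(\rho,\delta)$ be any point of $Y$.
\begin{itemize}
\item[(1)] Every irreducible subquotient of $I(\delta\chi)$ is a subquotient of $\Pi(\rho)^{\an}$.
\item[(2)] If Hypothesis \ref{hyp} holds and $\delta\chi$ is unitary, then the continuous principal series $(\Ind_B^G\delta\chi)^{\cC^0}$ is a quotient of $\Pi(\rho)$.
\end{itemize}
\end{thm}

We now explain the proof of Theorem \ref{intromain}. A map to a principal series is a $B$-eigenvector in the dual of $\Pi(\rho)^{\an}$. The dual $M^{\an}$ of $\widehat S^{\an}$ has no such vectors, since its cohomology for a compact open subgroup of $B$ is concentrated in degree $b$. In that degree the cohomology is the dual of $S^\dagger_\delta$. On the other hand, the derived $\fm_\rho$-torsion of $M^{\an}$ also vanishes below degree $b$, and under Hypothesis \ref{hyp} its cohomology in degree $b$ is the dual of $\Pi(\rho)^{\an}$. The two derived functors commute. Computing their composite in degree $b$ in both orders gives the theorem.

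The vanishing below degree $b$ rests on the fact that $\Pi(\rho)$ has Gelfand--Kirillov dimension at most $d$. This use of a dimension bound goes back to the miracle flatness of Gee--Newton \cite{GN}. Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS2}, building on \cite{AW}, asked whether the bound follows from the existence of an infinitesimal character, and Sorgdrager \cite{So} proved that it does for $\GL_2$. As we know no reference for $n>2$, we include a proof in Section \ref{dimension}. The method of taking symbols of central elements for a suitable non-uniform $p$-valuation is Sorgdrager's. We combine it with a dimension count in the style of Laumon's global nilpotent cone \cite{Lau}. Derived versions of Emerton's Jacquet functor, related to the complexes of Section \ref{reciprocity}, are studied in \cite{Fu} and \cite{Lee}.

\begin{rmk}
We do not determine the irreducible quotients which are not of Orlik--Strauch type, nor the principal series in the middle of $\Pi(\rho)^{\an}$. For non-automorphic $\rho$, Theorem \ref{intromain} shows that a principal series quotient forces $\rho$ to be trianguline. The converse would require trianguline $\rho$ to lie on $Y$, which we do not address.
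\end{rmk}

\section{Preliminaries}

\subsection{General notation}\label{notation}

Let $\cO$, $\varpi$ and $k$ be the ring of integers, a uniformizer and the residue field of $E$, and normalize $v_p(p)=1$. We enlarge $E$ whenever necessary, and irreducible means absolutely irreducible. Put $\fg=\Lie G\otimes_{\Q_p}E$, and let $Z(\fg)$ be the center of $U(\fg)$. Let $\overline N$ be the lower triangular unipotent subgroup. Put
\[
K=\prod_{v\in S_p}\big(1+p^2M_n(\cO_{L_v})\big),\qquad H_0=H\cap K\quad\text{for a closed subgroup }H\subseteq G .
\]
For a compact $p$-adic Lie group $H$, put $\Lambda(H)=\cO[[H]][1/p]$. We write $\Lambda=\Lambda(K)$, and $D=D(K,E)$ for the distribution algebra. For a $\Lambda$-module $X$, put $X^{\an}=D\otimes_\Lambda X$. The continuous dual $V'$ of a representation has the action $(g\mu)(v)=\mu(g^{-1}v)$.

We use the following results of Schneider--Teitelbaum \cite{ST1}, \cite{ST2}. Duality identifies admissible Banach (resp., locally analytic) representations of $K$ with finitely generated $\Lambda$-modules (resp., coadmissible $D$-modules). The map $\Lambda\to D$ is flat, and $(\Pi^{\an})'=(\Pi')^{\an}$ for an admissible Banach representation $\Pi$. Finitely generated submodules of coadmissible modules are closed. Recall also that $\Lambda(H)$ is flat over $\Lambda(H')$ if $H'\subseteq H$ is closed.

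Let $T^+=\{t\in T: N_t:=tN_0t^{-1}\subseteq N_0\}$. This monoid acts on $N_0$-invariant vectors by
\[
U_tv=\frac1{[N_0:N_t]}\sum_{u\in N_0/N_t}utv .
\]
For an admissible Banach representation $\Pi$ of $G$ and a character $\delta$ of $T$, put
\[
S_\delta(\Pi)=\{v\in(\Pi^{\an})^{N_0}: tv=\delta(t)v\text{ for }t\in T_0\},\qquad S^\dagger_\delta=S_\delta(\widehat S).
\]

\subsection{Grade}

The grade of a module $X$ over a ring $A$ is $j(X)=\inf\{i:\Ext^i_A(X,A)\neq0\}$. Let $H$ be a torsion-free compact $p$-adic Lie group. We need three standard facts.
\begin{itemize}
\item[(J1)] If $0\to X_1\to X\to X_2\to0$ is an exact sequence of finitely generated $\Lambda(H)$-modules, or of coadmissible $D$-modules, then $j(X)=\min(j(X_1),j(X_2))$ (\cite{Ve}, \cite[Section 8]{ST2}).
\item[(J2)] Suppose that $A$ is complete for a discrete filtration and $\gr A$ is a commutative regular noetherian domain. If $X$ has a good filtration, then $j(X)$ is the codimension of the support of $\gr X$ (\cite[Chapter III]{LvO}).
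\item[(J3)] A finite dimensional continuous representation $\sigma$ of $H$ has a resolution of length $\dim H$ by finitely generated projective $\Lambda(H)$-modules. The group $\Ext^i(\sigma,\Lambda(H))$ vanishes for $i\neq\dim H$, and has dimension $\dim\sigma$ for $i=\dim H$. This is Poincar\'e duality \cite{Laz}.
\end{itemize}

\begin{lem}\label{shift}
If $Q$ has a resolution of length at most $i$ by finitely generated projective modules and $j(X)>i$, then $\Hom(X,Q)=0$.
\end{lem}
\begin{proof}
The functors $\Ext^0(X,-),\dots,\Ext^i(X,-)$ vanish on the terms of the resolution. Now shift dimensions.
\end{proof}

\section{Representations with an infinitesimal character}\label{dimension}

This section is devoted to the following bound.

\begin{pro}\label{bound}
Let $X$ be a finitely generated $\Lambda$-module such that $Z(\fg)$ acts on $X^{\an}$ by a character. Then $j(X)\geq b$.
\end{pro}

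\subsection{Nilpotent polynomial matrices}

We work over $\overline k$. Fix $e\geq1$ and put $d_0=n(n-1)/2$. For nilpotent orbits $O,O'\subset\mathfrak{gl}_n$, let $\mathcal N(O,O')$ be the variety of nilpotent matrices
\[
\theta=\theta_0+\theta_1s+\dots+\theta_es^e\in M_n(\overline k[s]),\qquad \theta_0\in O,\quad\theta_e\in O'.
\]

\begin{lem}\label{cone}
We have $\dim\mathcal N(O,O')\leq ed_0+\frac12(\dim O+\dim O')$.
\end{lem}
\begin{proof}
View $\theta$ as a map $\cO_{\mathbf P^1}^n\to\cO_{\mathbf P^1}^n(e)$. The kernels of its powers are subbundles. They define a reduction to a parabolic subgroup $P\subseteq\GL_n$, with Lie algebra $\fp=\fl\oplus\fn_P$. We use the same letters for the associated vector bundles, and put $r=\dim\fn_P$. Then $\theta\in H^0(\fn_P(e))$. At the generic point, the centralizer of $\theta$ lies in $\fp$ and has dimension $\dim\fl$, by the Jordan normal form. Hence $\ad\theta:\fp\to\fn_P(e)$ has torsion cokernel.

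Let $\mathcal H_P$ be the algebraic stack of pairs consisting of a $P$-bundle on $\mathbf P^1$ and a section $\theta$ of $\fn_P(e)$ with this last property. Its deformations are controlled by the complex $\cC=[\fp\to\fn_P(e)]$ in degrees $0$ and $1$. For every line bundle $\mathcal L$ we have
\[
\mathbb H^2(\cC\otimes\mathcal L)=H^1(\coker(\ad\theta)\otimes\mathcal L)=0 .
\]
Taking $\mathcal L$ trivial, we see that $\mathcal H_P$ is smooth, of dimension minus the Euler characteristic of $\cC$. Since the bundle $\fp/\fn_P$ has degree zero, this dimension is $er-\dim\fl$. Taking for $\mathcal L$ the ideal sheaf of $\{0,\infty\}$, we see that evaluation at these two points is a smooth morphism $\mathcal H_P\to[\fn_P/P]^2$.

We have $\dim(O\cap\fn_P)\leq\frac12\dim O$ by the theorem of Spaltenstein and Steinberg \cite[Section 10]{Ja}. So the locus in $\mathcal H_P$ where the two values lie in $O$ and $O'$ has dimension at most
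\[
er-\dim\fl-2r+\tfrac12(\dim O+\dim O')=er-n^2+\tfrac12(\dim O+\dim O').
\]
Over the open substack where the underlying vector bundle is trivial, its trivializations form a $\GL_n$-torsor, which adds $n^2$ to the dimension. Finally, $\mathcal N(O,O')$ is a finite union of locally closed subsets on which the kernels of the powers of $\theta$ form families of subbundles. Each of these subsets maps injectively to one of the above torsors. Since $r\leq d_0$, the lemma follows.
\end{proof}

Write $A^{(p)}$ for the matrix obtained from $A$ by raising each entry to the $p$-th power.

\begin{lem}\label{cycle}
Let $f\geq1$ and let $c_\sigma\in\overline k^\times$ for $\sigma\in\Z/f\Z$. Let $\mathcal Z$ be the variety of tuples $(\theta^\sigma)_{\sigma\in\Z/f\Z}$ of nilpotent matrices in $M_n(\overline k[s])$ of degree at most $e$ such that
\begin{equation}\label{frob}
\theta^{\sigma+1}_0=c_\sigma\,(\theta^\sigma_e)^{(p)}\qquad\text{for all }\sigma .
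\end{equation}
Then $\dim\mathcal Z\leq efd_0$.
\end{lem}
\begin{proof}
The matrices $\theta_0^\sigma$ and $\theta_e^\sigma$ are nilpotent. We may fix the orbit $O_\sigma$ of each $\theta^\sigma_0$, and then $\theta_e^\sigma\in O_{\sigma+1}$ by (\ref{frob}). Put $\mathbf O=\prod_\sigma O_\sigma$. By Lemma \ref{cone}, the variety $\prod_\sigma\mathcal N(O_\sigma,O_{\sigma+1})$ has dimension at most $efd_0+\dim\mathbf O$. Partition it into finitely many smooth, irreducible, $\GL_n^f$-stable, locally closed subvarieties $\mathcal Y$.

The map $\alpha:\mathcal Y\to\mathbf O$, $(\theta^\sigma)\mapsto(\theta_0^\sigma)$, is equivariant. The tangent space of an orbit at $A$ is $[\mathfrak{gl}_n,A]$, so $d\alpha$ is surjective everywhere. By (\ref{frob}), $\alpha$ agrees on $\mathcal Z\cap\mathcal Y$ with a map whose differential is zero. So the tangent spaces of $\mathcal Z\cap\mathcal Y$ lie in $\ker d\alpha$, which has dimension $\dim\mathcal Y-\dim\mathbf O\leq efd_0$.
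\end{proof}

\subsection{Filtrations}\label{filtrations}

Consider one factor $1+p^2M_n(\cO_L)$ of $K$, where $L=L_v$. Let $e$ and $f$ be the ramification index and the residue degree of $L$, and let $\pi$ be a uniformizer. Let $u_1,\dots,u_f$ be a $\Z_p$-basis of the ring of integers of the maximal unramified subfield $L^{\rm ur}$. Put
\[
\omega_v=\frac1{p-1}+\frac1e,\qquad\omega(g)=v_p(g-1)-2+\omega_v .
\]
The function $v_p(g-1)$ is a $p$-valuation, and so is $\omega$ because $\frac1{p-1}<\omega_v<2$ (see \cite[Sections 23 and 26]{Sch}). The elements
\[
g_{i,l,\alpha\beta}=\exp(p^2\pi^iu_lE_{\alpha\beta})\qquad(0\leq i<e,\ 1\leq l\leq f,\ 1\leq\alpha,\beta\leq n)
\]
form an ordered basis, and $\omega(g_{i,l,\alpha\beta})=\omega_v+i/e$. Taking the product over $v$ gives a $p$-valuation $\omega$ on $K$ and an ordered basis $\mathcal B$.

Put $x_g=g-1$ for $g\in\mathcal B$. Elements of $D$ are series $\sum c_{\mathbf a}x^{\mathbf a}$ in the ordered monomials. With $|\mathbf a|=\sum a_g\omega(g)$, put
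\[
v_m\Big(\sum c_{\mathbf a}x^{\mathbf a}\Big)=\min_{\mathbf a}\big(v_p(c_{\mathbf a})+p^{-m}|\mathbf a|\big)\qquad(m\geq1).
\]
The corresponding norm is submultiplicative \cite[Proposition 4.2]{ST2}. Let $D_m$ be the completion of $D$, filtered by $v_m$. Filter $\Omega=k[[K]]$ by $\deg(\sum c_{\mathbf a}x^{\mathbf a})=\min\{|\mathbf a|:c_{\mathbf a}\neq0\}$. The two filtrations are related as follows.
\begin{itemize}
\item[$(*)$] Let $y\in\cO[[K]]$ have reduction $\overline y$ with $\deg\overline y\geq c$, and suppose that $p^{-m}c<v_p(\varpi)$. Then $v_m(y)\geq p^{-m}c$, and the class of $y$ in degree $p^{-m}c$ is given by the terms of $\overline y$ of degree $c$.
\end{itemize}
In particular the filtration on $\Omega$ is multiplicative. Write $X_g$ for the symbol of $x_g$, and $\epsilon$ for the symbol of $\varpi$. For the next lemma, compare \cite{So}.

\begin{lem}\label{compare}
\begin{itemize}
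\item[(1)] We have $\gr\Omega=k[X_g]_{g\in\mathcal B}$, and $\gr D_m=k[\epsilon^{\pm1}]\otimes_k\gr\Omega$ for $m\gg0$.
\item[(2)] Let $X^\circ$ be a finitely generated $\varpi$-torsion-free $\cO[[K]]$-module. Choose a good filtration on $\overline X=X^\circ/\varpi$. For $m\gg0$, there is a filtration on $D_m\otimes X^\circ$ whose graded module is $k[\epsilon^{\pm1}]\otimes_k\gr\overline X$.
\end{itemize}
\end{lem}
\begin{proof}
(1) The ordered monomials in the $X_g$ form a basis by construction, so it suffices to see that the $X_g$ commute. If $g,g'$ lie in the same factor, then $x_gx_{g'}-x_{g'}x_g=g'g(h-1)$ with $h\in1+p^4M_n(\cO_L)$. The coordinates of $h$ in the ordered basis are divisible by $p^2$. Hence
\[
\deg(h-1)\geq p^2\omega_v>2(\omega_v+1)>\omega(g)+\omega(g').
\]
This proves the claim for $\Omega$, and $(*)$ gives it for $D_m$.

(2) Choose an exact sequence $\overline F_2\to\overline F_1\to\overline F_0\to\overline X\to0$, with the $\overline F_i$ filtered free of finite rank, which remains exact after applying $\gr$. Since $X^\circ$ is flat over $\cO$, Nakayama's lemma lifts it to an exact sequence $F_2\to F_1\to F_0\to X^\circ\to0$ with the $F_i$ free. Filter $D_m\otimes F_i$ by multiplying the degrees of the basis vectors by $p^{-m}$. By $(*)$, for $m\gg0$ the maps are filtered, and the associated graded complex is $k[\epsilon^{\pm1}]\otimes\gr\overline F_\bullet$.

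Let $y\in D_m\otimes F_1$ have nonzero image $y'$ in $D_m\otimes F_0$. If $v_m(y)<v_m(y')$, then the symbol of $y$ comes from $\gr(D_m\otimes F_2)$, so we can increase $v_m(y)$ without changing $y'$. The filtrations are discrete, so after finitely many steps $v_m(y)=v_m(y')$. Thus $D_m\otimes F_1\to D_m\otimes F_0$ is strict, and its cokernel has the stated graded module.
\end{proof}

\subsection{Symbols of central elements}

\begin{proof}[Proof of Proposition \ref{bound}]
Choose a finitely generated $\cO[[K]]$-lattice $X^\circ\subset X$ and keep the notation of Lemma \ref{compare}. We will show that the support of $\gr\overline X$ has dimension at most $d$. This suffices. Indeed, $\dim K=b+d$, so (J2) then gives $\Ext^i_\Omega(\overline X,\Omega)=0$ for $i<b$. The module $\Ext^i(X^\circ,\cO[[K]])/\varpi$ embeds into this group, and Nakayama's lemma gives $j(X)\geq b$.

\emph{Step 1: the matrix units.} Fix $L=L_v$ and $\tau:L\hookrightarrow E$. Let $E^\tau_{\alpha\beta}$ be the matrix units in the $\tau$-component of $\fg$. Let $(u_l^*)$ and $(\gamma_i)$ be the bases dual to $(u_l)$ and $(\pi^i)$ for the trace forms of $L^{\rm ur}/\Q_p$ and $L/L^{\rm ur}$. If $Q$ is the Eisenstein polynomial of $\pi$, then $Q'(\pi)\gamma_i$ is the coefficient of $Z^i$ in $Q(Z)/(Z-\pi)$. This coefficient lies in $\pi^{e-1-i}(1+\pi\cO_L)$. The idempotent of $L\otimes E$ belonging to $\tau$ is $\sum_{i,l}\pi^iu_l\otimes\tau(\gamma_iu_l^*)$. So there are $\kappa\in E^\times$ and $a_i\in1+\varpi\cO$ such that, in $D$,
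\[
A_{\alpha\beta}:=\kappa E^\tau_{\alpha\beta}=\sum_{i,l}a_i\,\tau(\pi)^{-i}\tau(u_l^*)\log(g_{i,l,\alpha\beta}).
\]

\emph{Step 2: their symbols.} In the series $\log(1+x_g)$, only the terms $x_g^{p^h}/p^h$ can have minimal valuation. The term of $A_{\alpha\beta}$ with indices $(i,h)$ has valuation
\[
-i/e-h+p^{h-m}(\omega_v+i/e).
\]
Order the pairs $(i,h)$ by the value of $i+eh$. When we pass to $(i,h)$ from its predecessor, the valuation increases by $(p^{h-m}-1)/e$. This is clear for $i>0$. For $i=0$ it follows from $(p-1)\omega_v-(e-1)/e=p/e$. So the minimum is $\omega_v-m$, and it is attained exactly at
\[
(e-1,m-1),\quad(0,m),\quad(1,m),\quad\dots,\quad(e-1,m).
\]
Let $\sigma$ be the embedding of residue fields induced by $\tau$. Let $W^\sigma_{i,h}$ be the matrix with entries $\sum_l\sigma(\overline{u_l^*})X_{g_{i,l,\alpha\beta}}^{p^h}$. Let $s_\tau\in k[\epsilon^{\pm1}]$ be the symbol of $\tau(\pi)$, and write the symbol of $p$ as $c\,s_\tau^e$ with $c\in k^\times$. Then the matrix of symbols of $p^m\tau(\pi)^{e-1}A$ is $\theta^\sigma(s_\tau)$, where
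\[
\theta^\sigma(s)=\sum_{i=0}^{e-1}W^\sigma_{i,m}\,s^{e-1-i}+c\,W^\sigma_{e-1,m-1}\,s^e\ \in M_n(\gr\Omega[s]).
\]

\emph{Step 3: the equations.} Let $\phi_j$ be the coefficient of the characteristic polynomial which is homogeneous of degree $j$. The symmetrization of $\phi_j(A)$ lies in $Z(\fg)$. It is central in $D_m$ and acts on $D_m\otimes X^\circ$ by a scalar. So this module is killed by an element of the form $\phi_j(A)+(\text{terms of degree}<j\text{ in the }A_{\alpha\beta})$, with coefficients independent of $m$. Since $v_m(A_{\alpha\beta})\to-\infty$, the terms of lower degree do not contribute in degree $j(\omega_v-m)$ once $m$ is large. Fix such an $m$, large enough for all $v$, $\tau$, $j$ and for Lemma \ref{compare}.

It follows that $\phi_j(\theta^\sigma(s_\tau))$ kills $k[\epsilon^{\pm1}]\otimes\gr\overline X$. As $s_\tau$ is a nonzero multiple of a positive power of $\epsilon$, \emph{every coefficient} of the polynomial $\phi_j(\theta^\sigma(s))$ kills $\gr\overline X$. Therefore $\theta^\sigma(s)$ is nilpotent at each $\overline k$-point of the support of $\gr\overline X$.

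\emph{Step 4: the dimension.} Choose one $\tau$ above each $\sigma$, and write $\sigma+1$ for the embedding $y\mapsto\sigma(y)^p$. Then $W^{\sigma+1}_{e-1,m}=(W^\sigma_{e-1,m-1})^{(p)}$, so the $\theta^\sigma$ satisfy a relation (\ref{frob}). The matrix $(\sigma(\overline{u_l^*}))_{\sigma,l}$ is invertible, so the $\theta^\sigma$ determine the values of all the $X_g$ belonging to $v$. Thus the support of $\gr\overline X$ maps injectively to a product over $v$ of varieties as in Lemma \ref{cycle}. This product has dimension at most $\sum_v[L_v:\Q_p]\,d_0=d$.
\end{proof}

\section{Local applications}

\subsection{Maps to parabolic inductions}

We call an admissible locally analytic representation $V$ of $G$ \emph{pure} if $\Hom_D(X,V')=0$ for every coadmissible $X$ with $j(X)>b$.

\begin{lem}\label{parabolic}
Let $V$ be pure, let $P\supsetneq B$, and let $W$ and $\pi$ be as in the introduction. Then $\Hom_G(V,(\Ind_P^GW\otimes\pi)^{\an})=0$.
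\end{lem}
\begin{proof}
A nonzero map gives a nonzero $P$-equivariant map $V\to W\otimes\pi$. The target is a direct sum of finite dimensional representations of $P_0$, so $V$ maps nontrivially to one of them, say $\sigma$. Dually we get a nonzero map $D\otimes_{\Lambda(P_0)}\sigma'\to V'$. By (J3) and flatness, its source has grade at least $\dim P>b$. This contradicts purity.
\end{proof}

Let $\eta$ be a continuous character of $T$, and let $\mathrm{ev}\in I(\eta)'$ be evaluation at $1$. The dual of the space of functions in $I(\eta)$ supported on $BK=B\overline N_0$ is
\[
X_\eta=D\cdot\mathrm{ev}\cong D\otimes_{\Lambda(B_0)}\eta^{-1}.
\]
The module $I(\eta)'$ is a finite direct sum of translates of $X_\eta$ by elements of $\prod_v\GL_n(\cO_{L_v})$, and these elements normalize $K$. By (J3), $X_\eta$ has a projective resolution of length $b$. So $I(\eta)$ is pure by Lemma \ref{shift}.

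\begin{lem}\label{critical}
Every proper coadmissible quotient $Q$ of $X_\eta$ satisfies $j(Q)>b$.
\end{lem}
\begin{proof}
Here we use the usual presentation $D=\varprojlim_rD_r$ for the uniform group $K$. By \cite[Theorem 4.5]{ST2}, $\gr D_r$ is a polynomial ring over $\gr E$ in the symbols of the $g-1$ with $g\in\mathcal B$. Exactly $b$ elements $g\in\mathcal B$ lie in $B_0$. For these, $g-\eta(g)^{-1}$ kills $\mathrm{ev}$, and it has the same symbol as $g-1$ when $r$ is close to $1$. So $\gr(D_r\otimes X_\eta)$ is a quotient of the domain obtained from $\gr D_r$ by setting $b$ variables equal to zero.

For $r$ close to $1$, the module $D_r\otimes X_\eta$ is nonzero and has a projective resolution of length $b$, so its grade is at most $b$. By (J2), its graded module is therefore the whole domain, and all its proper quotients have grade $>b$. This applies to $D_r\otimes Q$ for $r$ close to $1$. Finally, $\Ext^i_D(Q,D)$ is coadmissible, with base change $\Ext^i_{D_r}(D_r\otimes Q,D_r)$ \cite[Lemma 8.4]{ST2}. Hence it vanishes for $i\leq b$.
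\end{proof}

\begin{pro}\label{surjective}
\begin{itemize}
\item[(1)] If $V$ is pure, then every nonzero $G$-equivariant map $V\to I(\eta)$ is surjective.
\item[(2)] The representation $I(\delta\chi)$ is irreducible if and only if $\delta$ is dominant.
\end{itemize}
\end{pro}
\begin{proof}
The submodule $\Delta_\eta=U(\fg)\,\mathrm{ev}$ of $I(\eta)'$ is the Verma module of highest weight $-d\eta$. By the main theorem of \cite{OS1}, $I(\eta)$ is irreducible if $\Delta_\eta$ is simple. In general, $\Delta_\eta$ contains a simple Verma submodule \cite[Chapter 4]{Hum}. Its highest weight vector has the form $u\cdot\mathrm{ev}$, with $u$ a weight vector in the enveloping algebra of $\overline N$, and it is an eigenvector for $B$. By Frobenius reciprocity it defines a nonzero map
\[
\iota:I(\eta)\longrightarrow I(\eta_1),
\]
where $\Delta_{\eta_1}$ is simple and hence $I(\eta_1)$ is irreducible. The image of the dual map $\iota'$ meets $X_\eta$, and therefore each of its translates, nontrivially. So $j(\coker\iota')>b$ by Lemma \ref{critical} and (J1).

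(1) Let $\phi':I(\eta)'\to V'$ be the dual of the given map. As $V$ is pure, $\phi'$ does not factor through $\coker\iota'$. So $\phi'\iota'$ is nonzero, and it is injective because $I(\eta_1)$ is irreducible. Thus $\ker\phi'$ embeds into $\coker\iota'$ and has grade $>b$. Since $I(\eta)$ is pure, $\ker\phi'=0$.

(2) Put $\eta=\delta\chi$. The weight $d\chi$ is the sum of the positive roots. By the simplicity criterion for Verma modules \cite[Theorem 4.8]{Hum}, $\Delta_\eta$ is simple exactly when $\delta$ is dominant. If it is not simple, then $u$ has no constant term. In that case $\iota$ kills the function which is supported on $B\overline N_0$ and equal to $1$ on $\overline N_0$, so $I(\eta)$ is reducible.
\end{proof}

\subsection{The derived eigenspace}

Let $R$ be a commutative noetherian $E$-algebra. Let $\fm$ be a maximal ideal with residue field $E$ such that $R_\fm$ is regular of dimension $\ell$. Fix a resolution $P_\bullet$ of $E=R/\fm$ of length $\ell$ by finitely generated projective $R$-modules. Since $\Ext^\ell_R(E,R)\cong E$, every $R$-module $M$ satisfies
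\begin{equation}\label{top}
\Ext^\ell_R(E,M)\cong M/\fm M .
\end{equation}

\begin{lem}\label{acyclic}
Let $H$ be a torsion-free compact $p$-adic Lie group, and let $M$ be a finitely generated projective $\Lambda(H)$-module with a commuting action of $R$.
\begin{itemize}
\item[(1)] Each $\Ext^i_R(E,M)$ has a finite filtration whose graded pieces are subquotients of $M/\fm M$. This holds equivariantly for any group acting $R$-linearly on $M$.
\item[(2)] Suppose that $j(M/\fm M)\geq c$. Then $\Ext^i_R(E,M)=0$ for $i<c$, and $\Ext^c_R(E,M)$ embeds into a module which has a resolution of length at most $c$ by finitely generated projective $\Lambda(H)$-modules.
\end{itemize}
\end{lem}
\begin{proof}
Put $C^\bullet=\Hom_R(P_\bullet,M)$. Each $C^i$ is a direct summand of a finite sum of copies of $M$. Let $Z^i\subseteq C^i$ be the cocycles. As $\fm$ is finitely generated, $\bigoplus_a\fm^aC^i$ is a finitely generated graded module over a polynomial ring over $\Lambda(H)$, and this ring is noetherian. So $\bigoplus_a(Z^i\cap\fm^aC^i)$ is finitely generated, which gives $Z^i\cap\fm^aC^i\subseteq\fm Z^i$ for large $a$. Since $\fm$ kills $H^i(C^\bullet)$, this group is a subquotient of $C^i/\fm^aC^i$. This proves (1).

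By (1) and (J1), each $H^i(C^\bullet)$ has grade at least $c$. Suppose that $C^\bullet$ is exact in degrees $<i$. Then $H^i(C^\bullet)$ embeds into $\coker(C^{i-1}\to C^i)$, which has a projective resolution of length $i$. If $i<c$, Lemma \ref{shift} gives $H^i(C^\bullet)=0$. Now (2) follows by induction.
\end{proof}

\subsection{A reciprocity formula}\label{reciprocity}

Keep $R$ and $\fm$ as above. Let $\Pi$ be an admissible Banach representation of $G$ on which $R$ acts by continuous $G$-equivariant maps. We assume that $M=\Pi'$ is projective over $\Lambda$, and that $Z(\fg)$ acts on $\Pi[\fm]^{\an}$ by a character. The dual of $\Pi[\fm]$ is $M/\fm M$. Put
\[
M^\flat:=\Ext^b_R(E,M),
\]
and let $\Pi^\flat$ be the admissible Banach representation of $G$ with dual $M^\flat$.

\begin{thm}\label{local}
\begin{itemize}
\item[(1)] The representation $\Pi^{\flat,\an}$ is pure, and each of its irreducible subquotients is a subquotient of $\Pi[\fm]^{\an}$.
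\item[(2)] For every continuous character $\delta$ of $T$,
\[
\Hom_G\big(\Pi^{\flat,\an},I(\delta\chi)\big)\cong\big\{\nu\in S_\delta(\Pi)':\ \fm\nu=0,\ \ \nu\circ U_t=\delta(t)\nu\text{ for }t\in T^+\big\}.
\]
\item[(3)] If $\nu$ is bounded for the norm of $\Pi$, then the corresponding map extends to a continuous map $\Pi^\flat\to(\Ind_B^G\delta\chi)^{\cC^0}$.
\end{itemize}
\end{thm}

We first introduce the complexes used in the proof. Let $A$ be a vector space with compatible actions of $\Lambda$ and $G$. No topology on $A$ is used. The groups $H^i(N_0,A):=\Ext^i_{\Lambda(N_0)}(E,A)$ are computed by the standard complex
\[
C^i(N_0,A)=\Hom_E(\Lambda(N_0)^{\otimes_E i},A).
\]
The monoid $T^+$ acts on it by the commuting chain maps
\[
(\varphi_tc)(y_1,\dots,y_i)=t^{-1}c(ty_1t^{-1},\dots,ty_it^{-1}).
\]
On $H^0(N_0,A)$ we have $\varphi_t=t^{-1}$. The next lemma accounts for the character $\chi$.

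\begin{lem}\label{twist}
There is a natural isomorphism $H^d(N_0,A)\cong A_{N_0}:=E\otimes_{\Lambda(N_0)}A$ under which
\[
\varphi_t(a)=\chi(t)\cdot\frac1{[N_0:N_t]}\sum_{u\in N_t\backslash N_0}t^{-1}ua .
\]
\end{lem}
\begin{proof}
By Lazard's comparison with Lie algebra cohomology \cite[V.2.4]{Laz}, $H^d(N_0,E)$ is the line $\mathcal L=\det(\Lie N)^*\otimes E$. This identification is compatible with restriction to open subgroups and with isomorphisms of groups. By (J3), $H^d(N_0,A)=H^d(N_0,\Lambda(N_0))\otimes_{\Lambda(N_0)}A$, and the first factor is one dimensional. Hence $H^d(N_0,A)=A_{N_0}\otimes\mathcal L$, and likewise for $N_t$.

The map $\varphi_t$ is restriction to $N_t$ followed by transport of structure. Restriction gives a natural transformation $A_{N_0}\to A_{N_t}$. Taking $A=\Lambda(N_0)$, we see that it is multiplication by a right $N_0$-invariant element of $E[N_t\backslash N_0]$. It is the identity for $A=E$, so it is the average over $N_t\backslash N_0$. Transport of structure acts by $t^{-1}$ on $A$ and by $\chi(t)$ on $\mathcal L$.
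\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{bound}, $j(M/\fm M)\geq b$. So (1) follows from Lemma \ref{acyclic}, the flatness of $\Lambda\to D$ and Lemma \ref{shift}. We also get
\begin{equation}\label{first}
\Ext^i_R(E,M^{\an})=0\quad(i<b),\qquad\Ext^b_R(E,M^{\an})=M^{\flat,\an}.
\end{equation}

We turn to (2). Put $\eta=\delta\chi$ and $r=b-d=\dim T$. Choose a $\Z_p$-basis $t_1,\dots,t_r$ of $T_0$, and elements $t_{r+1},\dots,t_h$ generating the monoid $T^+/T_0$. Let $\cK(A)$ be the total complex of the Koszul cochain complex of the operators $\varphi_{t_i}-\eta(t_i)$, $1\leq i\leq h$, on $C^\bullet(N_0,A)$. Define $\cK_0(A)$ in the same way, using only $t_1,\dots,t_r$. Both complexes lie in degrees $\geq0$ and are exact functors of $A$.

\emph{Step 1.} For an admissible locally analytic representation $V$ we have
\begin{equation}\label{degreezero}
H^0(\cK(V'))=\Hom_G(V,I(\eta)).
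\end{equation}
Indeed, by continuity the left side consists of the $N_0$-invariant $\mu\in V'$ with $\mu(tv)=\eta(t)\mu(v)$ for all $t\in T$. Such a $\mu$ is invariant under $\bigcup_{t\in T}tN_0t^{-1}=N$. So (\ref{degreezero}) is Frobenius reciprocity.

\emph{Step 2.} We compute the lowest cohomology of $\cK(M^{\an})$. The module $M^{\an}$ is projective over $D$, hence flat over $\Lambda(B_0)$ and over $\Lambda(N_0)$. By (J3), $H^i(N_0,M^{\an})=0$ for $i\neq d$. The module $H^d(N_0,M^{\an})=(M^{\an})_{N_0}$ is flat over $\Lambda(T_0)$. By Lemma \ref{twist}, for $i\leq r$ the operator $\varphi_{t_i}-\eta(t_i)$ acts on it as $\chi(t_i)(t_i^{-1}-\delta(t_i))$. These elements form a regular sequence in $\Lambda(T_0)$.

So $\cK_0(M^{\an})$ has cohomology only in degree $d+r=b$. This cohomology is the quotient of $M^{\an}$ by the images of the $t_i^{-1}-\delta(t_i)$ with $i\leq r$, and of the $g-1$ for finitely many topological generators $g$ of $N_0$. The sum of these images is closed: if $M$ is free, it is a finitely generated right $D$-submodule of a power of $D$, and the general case follows by taking direct summands. Hence the quotient is $S_\delta(\Pi)'$. By Lemma \ref{twist}, $\varphi_t$ acts on it by $\nu\mapsto\chi(t)\,\nu\circ U_t$. Adding the remaining operators, we obtain
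\begin{equation}\label{second}
H^i(\cK(M^{\an}))=0\quad(i<b),\qquad H^b(\cK(M^{\an}))=\{\nu\in S_\delta(\Pi)':\nu\circ U_t=\delta(t)\nu\text{ for }t\in T^+\}.
\end{equation}

\emph{Step 3.} The actions of $R$ and $G$ commute, so there is an identity of total complexes
\[
\cK\big(\Hom_R(P_\bullet,M^{\an})\big)=\Hom_R\big(P_\bullet,\cK(M^{\an})\big).
\]
By (\ref{first}), the cohomology of the left side in degree $b$ is $H^0(\cK(M^{\flat,\an}))$. By (\ref{second}), the cohomology of the right side in degree $b$ is $H^b(\cK(M^{\an}))[\fm]$. Together with (\ref{degreezero}), this proves (2).

For (3), run the same argument with $M$ in place of $M^{\an}$. If $M$ is free of rank $c$, the decomposition $K=B_0\overline N_0$ identifies the map $H^b(\cK_0(M))\to H^b(\cK_0(M^{\an}))$ with the inclusion $\Lambda(\overline N_0)^c\subset D(\overline N_0,E)^c$. So this map is injective for every projective $M$. By the Hahn--Banach theorem, its image contains all bounded functionals. A bounded $\nu$ as in (2) therefore comes from $H^b(\cK(M))[\fm]\cong H^0(\cK(M^\flat))$. By naturality, the corresponding $B$-eigenfunctional lies in $M^\flat$, so it is continuous on $\Pi^\flat$. Now (3) follows from Frobenius reciprocity.
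\end{proof}

\section{Global applications}

\subsection{Global setup and patching}

We return to the setting of the introduction and put $M=\widehat S{}'$. We use the following known facts.
\begin{itemize}
\item[(G1)] The torsion-free group $K$ acts freely on the adelic quotient, with finitely many orbits. So $M$ is finitely generated and projective over $\Lambda$. The ring $\TT$ is a quotient of the universal polarized deformation ring of $\overline\rho$ unramified outside $S$ (see \cite[Section 5.1]{BHS3}).
\item[(G2)] For every $\rho$, the center $Z(\fg)$ acts on $\Pi(\rho)^{\an}$ by a character. This is \cite[Theorem 1.1]{DPS1}, applied to the family of characters given by the Sen polynomials. Its hypotheses hold because of (G1), the semisimplicity of the Hecke action on classical forms, and the formula for their Hodge--Tate weights.
\item[(G3)] Let $t_p\in T^+$ have all its components equal to $\mathrm{diag}(p^{n-1},\dots,p,1)$. Then $S^\dagger_\delta$ is an increasing union of Banach spaces on which $U_{t_p}$ is compact, and $U_{t_p}$ maps each of them into the previous one. By Riesz theory, $S_\delta^\dagger$ is the topological direct sum of a finite dimensional space on which $U_{t_p}-\delta(t_p)$ is nilpotent and a space on which it is bijective. Moreover, $(\rho,\delta)\in Y$ if and only if $S^\dagger(\rho,\delta)\neq0$ (\cite[Sections 3.2 and 4.2]{Em}, \cite[Section 3]{Loe}).
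\item[(G4)] There is a fixed locally algebraic character $\zeta$ of $T$ with the following property. If $(\rho,\delta)\in Y$ and $v\in S_p$, then $\rho_v:=\rho|_{\Gal_{L_v}}$ is trianguline, and $D_{\rm rig}(\rho_v)[1/t]$ has a triangulation with parameters $(\delta\zeta)_{v,1},\dots,(\delta\zeta)_{v,n}$ (\cite[Theorem 6.3.13]{KPX}, \cite{BHS1}).
\end{itemize}

Let $R$ be a noetherian $E$-algebra which surjects onto $\TT[1/p]$ and is regular at the preimage $\fm$ of $\fm_\rho$. Such an $R$ always exists: take a power series ring over $\cO$ and invert $p$. By (G1) and (G2), Theorem \ref{local} applies to $(\widehat S,R,\fm)$.

\begin{pro}\label{identify}
Under Hypothesis \ref{hyp}, we can choose $R$ so that $\widehat S^\flat\cong\Pi(\rho)$.
\end{pro}
\begin{proof}
In case (a), take a surjection $R_0=\cO[[z_1,\dots,z_\ell]][1/p]\to\TT[1/p]$ with $\ell\geq b$. Its kernel contains $\ell-b$ elements which are linearly independent in the cotangent space at $\rho$. Let $R$ be the quotient of $R_0$ by these elements. Then $R_\fm$ is regular of dimension $b$, and $M^\flat\cong M/\fm M$ by (\ref{top}).

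In case (b) we use the patched module of \cite[Th\'eor\`eme 3.5]{BHS1}. There are an integer $g$ and a ring $R_\infty$, which is a power series ring in $g$ variables over the completed tensor product of the reduced $p$-torsion-free framed deformation rings at the places of $S$. Put $q=g+d+n^2|S|$. There are also a map $S_\infty=\cO[[y_1,\dots,y_q]]\to R_\infty$, a surjection $R_\infty/(y_1,\dots,y_q)\to\TT$, and an $R_\infty[1/p][G]$-module $M_\infty$. The module $M_\infty$ is finitely generated and projective over $S_\infty[[K]][1/p]=\Lambda(K\times\Z_p^q)$, and $M_\infty/(y_1,\dots,y_q)\cong M$ equivariantly.

Put $R=R_\infty[1/p]$. By (b) and local duality, the local deformation problems are unobstructed at $\rho$. So $R_\fm$ is regular of dimension $g+n^2|S|+n^2[F^+:\Q]=b+q$. The module $M_\infty/\fm M_\infty=M/\fm M$ is killed by the $y_i$, and it has grade at least $b$ over $\Lambda$ by Proposition \ref{bound}. So it has grade at least $b+q$ over $\Lambda(K\times\Z_p^q)$. By Lemma \ref{acyclic} and (\ref{top}), the complex $\Hom_R(P_\bullet,M_\infty)$ has cohomology only in degree $b+q$, where it is $M/\fm M$.

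Now tensor this complex with the Koszul chain complex of $y_1,\dots,y_q$, placed in degrees $-q,\dots,0$. The result is quasi-isomorphic to $\Hom_R(P_\bullet,M)$. Its cohomology in degree $b$ is the subspace of $M/\fm M$ killed by the $y_i$, which is all of $M/\fm M$. All these identifications are $G$-equivariant.
\end{proof}

\begin{lem}\label{automorphic}
If $\rho$ is automorphic and $\rho|_{\Gal_{F(\zeta_{p^\infty})}}$ is irreducible, then Hypothesis \ref{hyp}(a) holds.
\end{lem}
\begin{proof}
By (G1), the tangent space embeds into $H^1(\Gal_{F^+,S},\ad\rho)$. Since $\rho$ is irreducible, it comes from a cuspidal representation of $\GL_n(\mathbf A_F)$. The main theorem of \cite{Th} gives $H^1_f(F^+,\ad\rho)=0$. By \cite{Ca}, the Weil--Deligne representations of $\rho$ are pure at all finite places, so the local groups $H^2(F_v^+,\ad\rho)$ vanish. Hence the local quotient $H^1/H^1_f$ is zero for $v\nmid p$, and has dimension $[L_v:\Q_p]\,n(n+1)/2$ for $v\mid p$. These dimensions add up to $b$.
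\end{proof}

\subsection{Principal series quotients}

\begin{thm}\label{main}
Theorem \ref{intromain} and Theorem \ref{introcomplement}(1) hold.
\end{thm}
\begin{proof}
Choose any $R$ as above. By (G3), a functional $\nu$ as in Theorem \ref{local}(2) factors through the finite dimensional direct summand $S^\dagger(\rho,\delta)$ of $S^\dagger_\delta$. Therefore
\[
\Hom_G\big(\widehat S^{\flat,\an},I(\delta\chi)\big)\cong\big(S^\dagger(\rho,\delta)/\fm_{\rho,\delta}S^\dagger(\rho,\delta)\big)^* .
\]
The ideal $\fm_{\rho,\delta}$ acts nilpotently on $S^\dagger(\rho,\delta)$, so this space is nonzero exactly when $(\rho,\delta)\in Y$. Every nonzero map is surjective, by Theorem \ref{local}(1) and Proposition \ref{surjective}(1). Theorem \ref{introcomplement}(1) now follows from Theorem \ref{local}(1), and Theorem \ref{intromain} follows from Proposition \ref{identify}.
\end{proof}

\begin{thm}\label{ordinary}
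Assume Hypothesis \ref{hyp}, and suppose that $\delta\chi$ is unitary. Then every nonzero $G$-equivariant map $\Pi(\rho)^{\an}\to I(\delta\chi)$ extends to a surjection $\Pi(\rho)\to(\Ind_B^G\delta\chi)^{\cC^0}$.
\end{thm}
\begin{proof}
Let $\nu$ be the corresponding functional on $S^\dagger_\delta$. The operator $U=\delta_B(t_p)^{-1}U_{t_p}$ is a sum of elements of $G$, so it has norm at most $1$ for the supremum norm. Since $\chi\delta_B$ is unitary, the eigenvalue of $U$ on $\nu$ is a unit.

By (G3), we have $S^\dagger_\delta=S^{\rm ord}\oplus S^+$. Here $S^{\rm ord}$ is finite dimensional and $U$ has unit eigenvalues on it, while $U^a\to0$ pointwise on $S^+$. The projection onto $S^{\rm ord}$ is $\lim_aU^{a!}$, so it is bounded for the supremum norm. The functional $\nu$ factors through this projection, so it is bounded too. Theorem \ref{local}(3) gives the extension. Its image is closed because both representations are admissible, and it contains the dense subspace $I(\delta\chi)$.
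\end{proof}

\subsection{The locally analytic cosocle}

\begin{thm}\label{cosocle}
Theorem \ref{introcosocle} holds.
\end{thm}
\begin{proof}
If $\delta$ is dominant and $(\rho,\delta)\in Y$, then $I(\delta\chi)$ is an irreducible quotient by Theorem \ref{intromain} and Proposition \ref{surjective}(2).

Conversely, let $C\subseteq(\Ind_P^GW\otimes\pi)^{\an}$ be an irreducible quotient. The representation $\Pi(\rho)^{\an}$ is pure by Theorem \ref{local}(1) and Proposition \ref{identify}. So $P=B$ by Lemma \ref{parabolic}. Then $W\otimes\pi$ is a successive extension of characters of $T$, and $C$ embeds into some $I(\delta\chi)$. By Theorem \ref{intromain}, $C=I(\delta\chi)$ and $(\rho,\delta)\in Y$. Finally, $\delta$ is dominant by Proposition \ref{surjective}(2).
\end{proof}

\begin{cor}\label{classical}
Corollary \ref{introclassical} holds.
\end{cor}
\begin{proof}
By Lemma \ref{automorphic} and Theorem \ref{introcosocle}, we have to find the dominant $\delta$ with $(\rho,\delta)\in Y$. Any point $(\rho,\delta)\in Y$ gives a highest weight vector of weight $d\delta$ in $\Pi(\rho)^{\an}$. By (G2), $d\delta$ lies in the dot orbit of $\lambda$. So the dominant $\delta$ are those of the form $z^\lambda\psi$ with $\psi$ smooth. Let $\Psi$ be the set of smooth $\psi$ such that $(\rho,z^\lambda\psi)\in Y$. By \cite[Proposition 4.3.6]{Em}, $\Psi$ contains the set $\Psi_0$ of characters occurring in $(\pi_p)_N$.

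We show that $\Psi=\Psi_0$ by counting. Let $\mathrm{WD}_v$ be the Frobenius semisimple Weil--Deligne representation of $\rho_v$. By \cite{Ca}, it corresponds up to the usual normalization to the generic representation $\pi_v$. The de Rham representation $\rho_v$ is trianguline exactly when $\mathrm{WD}_v$ has a full flag of subrepresentations. If this fails for some $v$, then $\Psi$ is empty by (G4).

Otherwise, each $\mathrm{WD}_v$ is a direct sum of indecomposable representations attached to segments of characters, and $\pi_v$ is the full parabolic induction of the corresponding twisted Steinberg representations. By (G4), each $\psi\in\Psi$ gives a full flag in every $\mathrm{WD}_v$, and the sequences of graded pieces determine $\psi$. Each such sequence is a shuffle of the segments. This follows by induction, because dividing by a one dimensional subrepresentation removes the first character of one segment. On the other hand, by the geometric lemma of Bernstein--Zelevinsky, $\Psi_0$ is in bijection with the set of tuples of sequences obtained by shuffling the segments. Hence $|\Psi|\leq|\Psi_0|<\infty$, and $\Psi=\Psi_0\neq\emptyset$.

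This proves the main assertion and (1). For (2), the unnormalized Jacquet module of the Steinberg representation is $\delta_B$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AW} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem{Br} C. Breuil, \emph{Vers le socle localement analytique pour $\GL_n$ II}, Math. Ann. 361 (2015).
\bibitem{BD} C. Breuil, Y. Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.
\bibitem{BHS1} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem{BHS3} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem{BH} C. Breuil, F. Herzig, \emph{Ordinary representations of $G(\Q_p)$ and fundamental algebraic representations}, Duke Math. J. 164 (2015).
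\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, arXiv:2102.06188.
\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Co} P. Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$: vecteurs localement analytiques}, in Automorphic forms and Galois representations, vol. 1, Cambridge Univ. Press, 2014.
\bibitem{Do} G. Dospinescu, \emph{\'Equations diff\'erentielles $p$-adiques et modules de Jacquet analytiques}, arXiv:1111.4543.
\bibitem{DPS1} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.
\bibitem{DPS2} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. reine angew. Math. 801 (2023).
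\bibitem{Em} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem{Fu} W. Fu, \emph{A derived construction of eigenvarieties}, arXiv:2110.04797.
\bibitem{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{He} Y. He, \emph{Companion points and locally analytic socle conjecture for Steinberg case}, arXiv preprint, 2024.
\bibitem{HW} Y. Hu, H. Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. 10 (2022).
\bibitem{Hum} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal O$}, Amer. Math. Soc., 2008.
\bibitem{Ja} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, 2004.
\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
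\bibitem{Lau} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
\bibitem{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem{Lee} H. Lee, \emph{Towards the derived Jacquet--Emerton module functor}, arXiv:2205.13107.
\bibitem{LvO} H. Li, F. van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.
\bibitem{LXZ} R. Liu, B. Xie, Y. Zhang, \emph{Locally analytic vectors of unitary principal series of $\GL_2(\Q_p)$}, Ann. Sci. \'ENS 45 (2012).
\bibitem{Loe} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011).
\bibitem{OS1} S. Orlik, M. Strauch, \emph{On the irreducibility of locally analytic principal series representations}, Represent. Theory 14 (2010).
\bibitem{OS2} S. Orlik, M. Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).
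\bibitem{Sch} P. Schneider, \emph{$p$-adic Lie groups}, Springer, 2011.
\bibitem{ST1} P. Schneider, J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. 127 (2002).
\bibitem{ST2} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{So} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
\bibitem{SW} M. Strauch, Z. Wang, \emph{Trianguline representations and locally analytic principal series of $\GL_2(\Q_p)$}, arXiv:2608.05396.
\bibitem{Th} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem{Ve} O. Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. 4 (2002).
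\end{thebibliography}

\end{document}
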